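\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{lemAone}{Lemma A.1}
\newtheorem*{lemAtwo}{Lemma A.2}
\newtheorem*{lemAthree}{Lemma A.3}

\def\bA{{\mathbf A}}
\def\CC{{\mathbf C}}
\def\LL{{\mathbf L}}
\def\NN{{\mathbf N}}
\def\PP{{\mathbf P}}
\def\ZZ{{\mathbf Z}}
\def\cA{{\mathcal A}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cI{{\mathcal I}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
\def\wR{\widetilde{\mathcal R}}
\def\wA{\widetilde{\mathbf A}}
\def\cHom{{\mathcal H}om}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\RHom}{RHom}

\begin{document}

\title{Igusa algebras and their functional equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
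\maketitle

\setcounter{section}{-1}
\numberwithin{equation}{section}
\section{Introduction}

Let $f$ be a homogeneous polynomial of degree $r$ over a $p$-adic field whose residue field has $q$ elements. Its Igusa zeta function encodes the number of solutions of $f=0$ modulo each power of the maximal ideal. In the case of good reduction, Denef and Meuser \cite{D-M} proved that inverting $q$ and the eigenvalues of Frobenius multiplies this function by $q^{-rs}$.

Now let $f$ be any non constant polynomial on $X=\CC^m$, and let $X_n$ be the variety of $n$-jets along which $f$ has order exactly $n$. Denef and Loeser \cite{D-L1} introduced the motivic Igusa function
\begin{equation}
Z(s)=\sum_{n\geq 0}\,[X_n]\,\LL^{-ns-(n+1)m},
\end{equation}
together with its twists by characters. They proved that it is rational and that its value at $s=-\infty$ is given by nearby cycles. For homogeneous $f$ they obtained the functional equation $Z(s)^\vee=\LL^{-rs}Z(s)$; versions relative to $X$ are due to Bittner \cite{Bi}. All these statements take place in Grothendieck groups. In Remark 2 of \cite[2.1]{D-L1} it is asked whether the theory exists at the level of complexes.

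\bigskip

Each coefficient of (0.1) is the class of a complex. If $\pi_n:X_n\to X$ is the projection and $\Lambda$ is a field of coefficients, one may take
$$
\cI_n=R\pi_{n!}\Lambda\,[2nm],\quad\hbox{with dual}\quad \cR_n=R\cHom(\cI_n,\Lambda_X).
$$
The difficulty lies in the functional equation. It compares the expansions of a rational function of $\LL^{-s}$ at $0$ and at $\infty$, and so it cannot be formulated for one $n$ at a time.

We shall make $\cR=\bigoplus_{n\geq0}\cR_n$ into a graded algebra, which we call the Igusa algebra of $f$. For a graded module, the expansion at $\infty$ of the Hilbert series is the Euler characteristic of the local cohomology $\Gamma_+$ with respect to the elements of positive degree. Our main result, Theorem 3.1.1, computes this local cohomology: for every polynomial $f$ there are canonical isomorphisms
\begin{equation}
(\Gamma_+\cR)_{-n}\simeq\cI_n\quad(n\geq0),\qquad(\Gamma_+\cR)_n=0\quad(n>0).
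\end{equation}
In other words, the Igusa algebra is Gorenstein over $X$. This holds with coefficients of any characteristic and with a twist by any local system on $\CC^\times$. For homogeneous $f$ the exponent $r$ of Denef and Meuser becomes the Gorenstein shift (3.3). As an application we show that a Jordan block of size $k$ of the local monodromy at $x$ forces the sum of the Betti numbers of the fibers of $X_1,\ldots,X_n$ over $x$ to grow at least like $n^k$ (Theorem 4.2.1).

Two limitations should be stated. We work with sheaves for the complex topology and do not keep track of weights. Thus (0.2) lifts the functional equation in the Betti realization, and not in a category of motives. Also, we do not prove the monodromy conjecture of \cite[2.4]{D-L1}, on which see \cite{D-Y}, \cite{Es}, \cite{B-S-Z} for recent progress. Theorem 4.2.1 goes in the opposite direction, from monodromy to jets.

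\bigskip

The cohomology of a single contact locus was studied by Budur, Fern\'andez de Bobadilla, L\^e and Nguyen \cite{BBLN}, following \cite{E-L-M} and \cite{Mc}. We borrow from them the filtration defined by a relatively ample exceptional divisor. Products defined by collision of points come from the factorization structure of Kapranov and Vasserot \cite{K-V}. The closest work is that of Budur \cite{Bu}. He constructs such a product on the formal loops of an affine variety and degenerates it to the logarithmic cohomology ring of Ganatra and Pomerleano \cite{G-P}. For log Calabi--Yau varieties with maximal boundary he deduces that the part of cohomological degree zero is Gorenstein. Our section 2 is an analogue for contact loci of his product and degeneration, with a different construction. The form of (0.2) is modelled on Stanley's reciprocity \cite{St} and on duality in group cohomology \cite{B-C}, \cite{Gr}. It is also suggested by the arc--Floer conjecture of \cite{BBLN}, since a symplectomorphism and its inverse have dual Floer cohomology. We use no Floer theory.

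The paper is organized as follows. Section 1 collects some homological algebra. In section 2 we construct the Igusa algebra by means of holomorphic discs and relate it to an embedded resolution. The functional equation is proved in section 3, and section 4 treats nearby cycles. Three lemmas on holomorphic discs are proved in the appendix.

\section{Graded algebras and local cohomology}

\subsection{Conventions}
We fix an algebraically closed field $\Lambda$. Complexes of sheaves of $\Lambda$-vector spaces are regarded as objects of the derived $\infty$-category. From now on all functors are derived, and algebras are associative up to coherent homotopy. Graded objects are treated degree by degree.

A filtered object is a sequence of morphisms $F^{b+1}\to F^b$, $b\in\ZZ$. Equivalently, it is a graded module over $\Lambda[\hbar]$, where $\hbar$ lowers $b$ by one. Its underlying object is the colimit for $b\to-\infty$. This functor and the functor $\gr$ commute with tensor products and colimits. We call a filtered complex \emph{bounded} if $F^b=0$ for $b\gg0$. By descending induction, a morphism of bounded filtered complexes is an isomorphism as soon as it is one on $\gr$.

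\subsection{Supports}
If $S$ is locally closed in a space $H$, we write $\Lambda_S$ for the constant sheaf on $S$ extended by zero. Then $\RHom(\Lambda_S,\Lambda_H)$ computes the cohomology $H^*_S(H)$ with supports in $S$, and $\Lambda_S\otimes\Lambda_{S'}=\Lambda_{S\cap S'}$.

Suppose that $S\cap S'$ is closed in $S$ and open in $S'$. There is then a unique morphism $\Lambda_S\to\Lambda_{S'}$ which is the identity on the stalks at points of $S\cap S'$. We call it \emph{canonical}. A composite $\Lambda_S\to\Lambda_{S'}\to\Lambda_{S''}$ of canonical morphisms is the identity on $S\cap S''$ provided $S\cap S''\subset S'$. The same holds for local systems on $S$ and $S'$ identified over $S\cap S'$.

\subsection{Intervals}
We use the following result \cite[Theorem 5.4.5.9]{Lu}. In a symmetric monoidal $\infty$-category, an algebra is the same as a family of objects $C(\Omega)$, indexed by the open intervals $\Omega\subset(-1,1)$, with operations
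$$
C(\Omega_1)\otimes\cdots\otimes C(\Omega_p)\longrightarrow C(\Omega)
$$
for disjoint $\Omega_a\subset\Omega$ and $p\geq0$, which are coherently compatible with composition and are isomorphisms for $p=1$. In the categories we consider, such a family indexed by compact intervals gives one indexed by open intervals, by taking the filtered colimit over the compact intervals contained in $\Omega$.

\subsection{Local cohomology}
Let $\bA$ be a graded algebra over $\Lambda$ or $\Lambda[\hbar]$ whose cohomology $A$ is graded commutative, and let $\sigma\in A$ be homogeneous of even cohomological degree. There is a morphism of algebras $\bA\to\bA[\sigma^{-1}]$ such that
$$
H^*(\bA[\sigma^{-1}]\otimes_\bA M)=H^*(M)[\sigma^{-1}]
$$
for every left module $M$, and likewise for right modules \cite[7.2.3]{Lu}. Its fiber $\Gamma_\sigma$ is a bimodule. For a finite family $\sigma_1,\ldots,\sigma_e$ we set
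$$
\Gamma=\Gamma_{\sigma_1}\otimes_\bA\cdots\otimes_\bA\Gamma_{\sigma_e}.
$$
The complex $\Gamma\otimes_\bA M$ is the total fiber of a cube of localizations of $M$. This gives a natural spectral sequence, with finitely many columns,
\begin{equation}
E_2^{p,q}=H^p_{(\sigma_1,\ldots,\sigma_e)}(H^*(M))^q\Longrightarrow H^{p+q}(\Gamma\otimes_\bA M).
\end{equation}

Suppose that $A=\bigoplus_{n\geq0}A_n$ is a finite module over $\Lambda[\sigma_1,\ldots,\sigma_e]$ and that the $\sigma_i$ have positive degree $n$. Call a module \emph{torsion} if each of its cohomology classes is killed by $A_n$ for $n\gg0$. Then $\Gamma$ is torsion. The cone of $\Gamma\to\bA$ is a finite extension of modules over the $\bA[\sigma_i^{-1}]$, so it receives no non zero morphism from a torsion module. Hence $\Gamma\to\bA$ is universal among morphisms from torsion right modules, and does not depend on the $\sigma_i$. In this case we write $\Gamma_+M=\Gamma\otimes_\bA M$, also when $M$ is a sheaf of modules.

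\section{Igusa algebras}

\subsection{}
Let $X=\CC^m$, let $f$ be a non constant polynomial, let $D=f^{-1}(0)$, and let $j:X\setminus D\to X$ be the inclusion. As in \cite{D-L1}, $\bar f:X_n\to\CC^\times$ sends a jet $\varphi$ to the coefficient of $t^n$ in $f(\varphi(t))$. We put $X_{n,x}=\pi_n^{-1}(x)$.

A finite dimensional representation $\rho$ of $\ZZ$ over $\Lambda$ defines a local system $\cL_\rho$ on $\CC^\times$. We identify $\alpha\in\Lambda^\times$ with the corresponding character. We set
$$
\cI_n(\rho)=\pi_{n!}\bar f^*\cL_\rho\,[2nm],\qquad\cR_n(\rho)=\cHom(\cI_n(\rho^\vee),\Lambda_X),
$$
with the convention that both vanish for $n<0$. We put $\cR(\rho)=\bigoplus_n\cR_n(\rho)$ and $\bA(\rho)=R\Gamma(X,\cR(\rho))$. The trivial character is omitted from the notation.

Choose a composition of blowing ups $h:Y\to X$, with centers over $D$, such that $Y$ is smooth and $E=h^{-1}(D)$ has simple normal crossings. Let $E_i$, $i\in J$, be the components of $E$, and let $E_I^\circ$ be the set of points lying exactly on the $E_i$ with $i\in I$. The morphism $h$ is the blowing up of an ideal $\mathfrak b=(g_0,\ldots,g_k)$ whose zeros lie in $D$. We denote by $N_i$, $\nu_i-1$ and $b_i$ the orders along $E_i$ of $f$, of the jacobian of $h$, and of $\mathfrak b$.

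\begin{theorem}
There are natural products $\cR_n(\rho)\otimes\cR_{n'}(\rho')\to\cR_{n+n'}(\rho\otimes\rho')$, coherently associative and unital, and independent of $h$. The algebra $A=H^*(\bA)$ is graded commutative. There are classes $\sigma_i\in H^{2\nu_i}(X,\cR_{N_i})$, $i\in J$, such that $H^*(\bA(\rho))$ and $H^*(\cR(\rho)_x)$ are finite modules over $\Lambda[\sigma_i,\,i\in J]$, for all $\rho$ and all $x\in X$.
\end{theorem}

The proof occupies the rest of this section.

\subsection{Holomorphic discs}
Let $\Delta$ be the open unit disc, and let $H$ be the Banach space of continuous maps $\varphi:\bar\Delta\to X$ holomorphic on $\Delta$. Let $\cK$ be the set of non empty compact convex subsets of $\Delta$. By an interval we mean a member of $\cK$ contained in the real line, possibly a point. For $K\in\cK$ put
$$
n_K(\varphi)=\sum_{t\in K}\ord_t(f\circ\varphi),\qquad b_K(\varphi)=\sum_{t\in K}\min_l\,\ord_t(g_l\circ\varphi).
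$$
Both functions are upper semicontinuous on $H$, by Rouch\'e's theorem. Since $\mathfrak b$ contains a power $f^c$, we have $b_K\leq c\,n_K$.

If $f\circ\varphi\neq0$, then $\varphi$ has a unique lifting $\tilde\varphi:\Delta\to Y$. Let $\mu_K(\varphi)\in\NN^J$ be the family of the degrees on $K$ of the divisors $\tilde\varphi^*E_i$. For $U$ open in $X$ and $V$ open in $Y$, set
\begin{align*}
S(K,U;n,b)&=\{\varphi\mid\varphi(K)\subset U,\ n_K(\varphi)=n,\ b_K(\varphi)\geq b\},\\
S'(K,V;\mu)&=\{\varphi\mid f\circ\varphi\neq0,\ \tilde\varphi(K)\subset V,\ \mu_K(\varphi)=\mu\}.
\end{align*}
The first set is locally closed. By Lemma A.1, the lifting and its divisors near $K$ vary continuously on each set $\{n_K=n,\ b_K=b\}$. So the second set is open in one of these, and there is a finite partition into open and closed subsets
\begin{equation}
S(K,U;n,b)\setminus S(K,U;n,b+1)=\coprod_\mu S'(K,h^{-1}(U);\mu),
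\end{equation}
where $\mu$ satisfies $\sum N_i\mu_i=n$ and $\sum b_i\mu_i=b$.

Suppose that $K$ is an interval and that $n_K(\varphi)=n$. Write $f\circ\varphi=Pu$, where $P$ is monic with its roots in $K$ and $u$ does not vanish on $K$. The logarithms of $u$ on $K$ form a $\ZZ$-torsor over $\{n_K=n\}$, to which $\rho$ associates a local system. For $K=\{0\}$ this is $\bar f^*\cL_\rho$. Taking $\arg(t-a)$ in $[0,\pi]$ for each root $a$, we identify these logarithms with those of $f\circ\varphi$ on a thin strip just above $K$. Restriction then identifies the torsors attached to $K$ and to any subinterval, in a transitive way.

We denote by $\cF(K,U;n,b,\rho)$ the local system associated to $\rho^\vee$ on $S(K,U;n,b)$, extended by zero to $H$. We define $\cF'(K,V;\mu,\rho)$ similarly. When $\rho$ is trivial we allow any $K\in\cK$.

\begin{lem}
Let $K_1,\ldots,K_p$ be disjoint and contained in $K$, with $p\geq0$. Assume $U\subset\bigcap U_a$, $n=\sum n_a$, $b\leq\sum b_a$ and $\rho=\bigotimes\rho_a$. There is a canonical morphism
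$$
\cF(K,U;n,b,\rho)\longrightarrow\bigotimes_a\cF(K_a,U_a;n_a,b_a,\rho_a),
$$
and these morphisms are compatible with composition. The same holds for $\cF'$, with $V\subset\bigcap V_a$ and $\mu=\sum\mu_a$.
\end{lem}

\begin{proof}
Let $S$ and $S_a$ be the corresponding subsets of $H$. We use the inequalities $n_K\geq\sum n_{K_a}$ and $b_K\geq\sum b_{K_a}$. Inside $S$, the set $S\cap\bigcap S_a$ is defined by the closed conditions $n_{K_a}\geq n_a$ and $b_{K_a}\geq b_a$. Inside $\bigcap S_a$, it is defined by the open conditions $n_K\leq n$ and $\varphi(K)\subset U$. So the canonical morphism exists. For a composite, the same inequalities show that a disc satisfying the outer and the inner conditions satisfies the intermediate ones, and 1.2 applies.

For $\cF'$ the closed conditions are $\mu_{K_a}\geq\mu_a$, and the open ones are $n_K\leq n$ and then $\tilde\varphi(K)\subset V$. Here we use Lemma A.1.
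\end{proof}

\begin{lem}
If $K_1\subset K$ and the other data are unchanged, the canonical morphism becomes an isomorphism after applying $\RHom(\,\cdot\,,\Lambda_H)$. This holds for $\cF$ and for $\cF'$.
\end{lem}

\begin{proof}
We may assume that $K_1$ is a point $a$. For $0\leq\lambda\leq1$ let $K_\lambda=a+\lambda(K-a)$, let $\cF_\lambda$ be the sheaf attached to $K_\lambda$, and put $C_\lambda=\RHom(\cF_\lambda,\Lambda_H)$. Set
$$
r_\lambda\varphi(t)=\varphi(a+\lambda(t-a)).
$$
This is jointly continuous in $\lambda$ and $\varphi$.

Fix $\lambda>0$. Then $r_\lambda^*\cF_1=\cF_\lambda$, so there is a pull-back $r_\lambda^*:C_1\to C_\lambda$. Let $r:H\times[\lambda,1]\to H$ be the homotopy $(\varphi,\kappa)\mapsto r_\kappa\varphi$. The argument of Lemma 2.2.1 gives a canonical morphism ${\rm pr}_1^*\cF_1\to r^*\cF_1$. Restricting it to the two ends of $[\lambda,1]$ shows that the composite of $r_\lambda^*$ with the canonical morphism $C_\lambda\to C_1$ is the identity on cohomology. The composite in the other order equals $C_\lambda\to C_{\lambda^2}\to C_\lambda$, which is the identity for the same reason. So $C_\lambda\to C_1$ is an isomorphism.

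Finally, $\cF_0$ is the filtered colimit of the $\cF_\lambda$ for $\lambda\to0$, as one sees on stalks. Hence $C_0=\lim C_\lambda\simeq C_1$.
\end{proof}

For $K=\{0\}$, the presheaves
\begin{align*}
U&\longmapsto\RHom(\cF(K,U;n,b,\rho),\Lambda_H),\\
V&\longmapsto\RHom(\cF'(K,V;\mu,\rho),\Lambda_H)
\end{align*}
are sheaves, being direct images under $\varphi\mapsto\varphi(0)$ and $\varphi\mapsto\tilde\varphi(0)$. We denote them by $F^b\cR_n(\rho)$ and $\cR'_\mu(\rho)$. The space $H$ is the product of the space of $n$-jets and a Banach space. By Verdier duality it follows that $F^b\cR_n(\rho)=\cR_n(\rho)$ for $b\leq0$. For $b>cn$ we have $F^b\cR_n(\rho)=0$. We write $\wR_n(\rho)$ for the resulting filtered object.

The morphisms of Lemma 2.2.1 are morphisms of ordinary sheaves and compose strictly, and the functor $\RHom(\,\cdot\,,\Lambda_H)$ is lax symmetric monoidal. By Lemma 2.2.2 and 1.3, the $\wR_n(\rho)$ form a filtered algebra on $X$, and the $\cR'_\mu(\rho)$ form an algebra on $Y$. Precisely, they are lax monoidal functors of $(n,b,\rho)$ and of $(\mu,\rho)$, exact in $\rho$. The products on $\cR(\rho)$ involve only $b=0$, so they do not depend on $h$.

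By (2.1) we have exact sequences $0\to\bigoplus_\mu\cF'(\mu)\to\cF(b)\to\cF(b+1)\to0$, whose first arrows commute with the morphisms of Lemma 2.2.1. Thus there is a multiplicative isomorphism
\begin{equation}
\gr\wR(\rho)\simeq h_*\cR'(\rho),
\end{equation}
where $\cR'_\mu$ is placed in degrees $n=\sum N_i\mu_i$ and $b=\sum b_i\mu_i$.

When $\rho$ is trivial, the product of two cohomology classes can be formed at any pair of distinct points of $\Delta$. The cohomology groups attached to the members of $\cK$ are identified without ambiguity, since $\cK$ is filtered. Nearby pairs lie in a common pair of disjoint closed discs, so they give the same product. The space of pairs being connected, the cohomology algebras of $\wR$ and of $\cR'$ on any open set are graded commutative.

\subsection{Computation on the resolution}
Let $y\in E_I^\circ$. We call a coordinate polydisc $V$ centered at $y$ \emph{adapted} if it meets only the $E_i$ with $i\in I$, and these are given by coordinates $y_i=0$. Put
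$$
B(\rho)=\bigoplus_\mu H^*(V,\cR'_\mu(\rho)),\qquad B_c(\rho)=\bigoplus_\mu H^*_c(V,\cR'_\mu(\rho)).
$$
By Lemma A.2, $S'(\{0\},Y;\mu)$ is a complex submanifold of $H$ of codimension $\sum\nu_i\mu_i$. Let $\tau^\mu\in H^*(Y,\cR'_\mu)$ be its Thom class. We write $\tau_i$ when $\mu$ is the $i$-th basis vector $e_i$.

\begin{prop}
The complexes $\cR'_\mu(\rho)$ are algebraically constructible, and $B(\rho)$ maps isomorphically to the cohomology of the stalk at $y$. Moreover:
\begin{enumerate}
\item[(1)] $B=\bigwedge(\theta_i,\,i\in I)\otimes\Lambda[\tau_i,\,i\in I]$, where the $\theta_i$ are the standard generators of $H^1(V\setminus E)$.
\item[(2)] $B_c$ is a free $B$-module on one generator $w$, of multidegree $\sum_{i\in I}e_i$ and of cohomological degree $2\sum_{i\in I}\nu_i+2(m-|I|)$.
\item[(3)] Let $\alpha$ be a character. If $\alpha^{N_i}=1$ for all $i\in I$, then $B(\alpha)$ contains an invertible element of degree zero. Otherwise $B(\alpha)=B_c(\alpha)=0$.
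\end{enumerate}
\end{prop}

\begin{proof}
Only those $\mu$ with support in $I$ contribute. For such $\mu$ and for $\varphi\in S'(\{0\},V;\mu)$, write $y_i\circ\tilde\varphi=t^{\mu_i}u_i$. By Lemma A.3, the map $(u_i(0))_{i\in I}$ is a weak homotopy equivalence to $(\CC^\times)^I$. By the Thom isomorphism, $H^*(V,\cR'_\mu(\rho))$ is therefore the cohomology of this torus, shifted by $2\sum\nu_i\mu_i$, with coefficients in the local system of monodromies $\rho(N_i)$.

This description does not change when $V$ is replaced by a smaller polydisc centered at a point of $E_I^\circ$. The assertion on stalks follows. It also follows that, if $L$ is the support of $\mu$, then $\cR'_\mu(\rho)$ is the direct image from $E_L^\circ$ of a complex with locally constant cohomology of finite rank. This proves constructibility.

If $L\subsetneq I$, this direct image has no cohomology with compact support on $V$. Indeed, after a real blowing up it is constant along $|y_i|\in[0,1)$ for $i\in I\setminus L$, and $H^*_c([0,1))=0$. If $L=I$, its cohomology with compact support is its cohomology tensored with $H^*_c(V\cap E_I^\circ)$, which is a line in degree $2(m-|I|)$. So (2) follows from (1). We also get (3), the invertible element being a trivialization of $(f\circ h)^*\cL_\alpha$ on $V\setminus E$.

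It remains to compute the products. For $\varphi\in S'(K,V;\mu)$, let $P_\varphi$ be the family of monic polynomials defining the divisors $\tilde\varphi^*E_i$ on $K$. Let $Z_P$ be the closed subset of $S'(K,V;\mu)$ where $P_\varphi=P$. By Lemma A.2 it is a complex submanifold of $H$. When $P$ moves along a path, the $Z_P$ form a cooriented submanifold of $H\times[0,1]$, which near each of its points is a product over $[0,1]$. Hence the image of the Thom class of $Z_P$ in the cohomology with supports in $S'(K,V;\mu)$ does not depend on $P$. Taking $0\in K$ and $P=(t^{\mu_i})$, we see that it is $\tau^\mu$.

If $P'$ and $P''$ have their roots in disjoint sets $K_1,K_2\subset K$, the corresponding submanifolds are transversal, by the description of tangent spaces in Lemma A.2. The part of their intersection lying in $S'(K,V;\mu'+\mu'')$ is $Z_{P'P''}$. Thus $\tau^{\mu'}\tau^{\mu''}=\tau^{\mu'+\mu''}$.

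Finally, multiply $\tau^\mu$, placed at $0$, by a class $\theta\in H^*(V\setminus E)=H^*((\CC^\times)^I)$, placed at $a>0$, inside $K=[0,a]$. The result is the Thom class of $Z_{(t^{\mu_i})}$ times the pull-back of $\theta$ by $(a^{\mu_i}u_i(a))_{i\in I}$. The $u_i$ do not vanish on $K$, so this map is homotopic to $(u_i(0))_{i\in I}$. Hence multiplication by $\tau^\mu$ is an isomorphism from $H^*(V\setminus E)$ to $H^*(V,\cR'_\mu)$. This gives (1).
\end{proof}

\subsection{Proof of Theorem 2.1.1}
The set $S'(\{0\},Y;e_i)$ is the inverse image of a constructible set of $l$-jets, for $l$ large \cite[Lemma 3.4]{D-L2}. This set of jets is smooth of codimension $\nu_i$. Its closure in $\{\ord f\leq N_i\}$ is contained in $\{\ord f=N_i,\ \ord\mathfrak b\geq b_i\}$, and so has a cycle class
$$
\sigma_i\in H^{2\nu_i}(X,F^{b_i}\cR_{N_i}).
$$
By (2.1), taking the closure adds no point with $\ord\mathfrak b=b_i$. Hence the image of $\sigma_i$ under (2.2) is $\tau_i$. The theorem now follows from the next proposition, by setting $\hbar=1$.

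\begin{prop}
The cohomology of $\wR(\rho)$ on $X$, and that of its stalk at any point $x$, are finite modules over $\Lambda[\hbar][\sigma_i,\,i\in J]$.
\end{prop}

\begin{proof}
By exactness we may assume that $\rho$ is a character. Let $M$ be one of these modules. Let $M'$ be the cohomology of $\cR'(\rho)$ on $Y$, respectively on $h^{-1}(x)$. By Proposition 2.3.1, multiplication by $\tau_i$ is an isomorphism $\cR'_\mu(\rho)\to\cR'_{\mu+e_i}(\rho)[2\nu_i]$ whenever $\mu_i\geq1$. So $M'$ is generated over $\Lambda[\sigma_i]$ by its components with $\mu\in\{0,1\}^J$, which are finite dimensional.

By (2.2), $M/\hbar M$ is a submodule of $M'$, and is therefore finite. For fixed $n$, the module $M$ vanishes in degrees $b>cn$. By descending induction on $b$, homogeneous liftings of generators of $M/\hbar M$ generate $M$.
\end{proof}

\section{Functional equation}

\subsection{}
By Theorem 2.1.1 and 1.4, the graded complex of sheaves $\Gamma_+\cR(\rho)$ is defined, and depends only on $f$ and $\rho$. Multiplication on the right gives products $\Gamma_+\cR(\rho)\otimes\cR(\rho')\to\Gamma_+\cR(\rho\otimes\rho')$.

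\begin{theorem}
Let $f$ be any non constant polynomial.
\begin{enumerate}
\item[(1)] The morphism $(\Gamma_+\cR)_0\to\cR_0=j_*\Lambda$ identifies $(\Gamma_+\cR)_0$ with $j_!\Lambda$.
\item[(2)] For every $\rho$ and every $n\in\ZZ$, the pairing
$$
(\Gamma_+\cR(\rho))_{-n}\otimes\cR_n(\rho^\vee)\longrightarrow(\Gamma_+\cR)_0=j_!\Lambda\longrightarrow\Lambda_X
$$
induces an isomorphism
$$
(\Gamma_+\cR(\rho))_{-n}\simeq\cHom(\cR_n(\rho^\vee),\Lambda_X)=\cI_n(\rho).
$$
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem 3.1.1}
Let $\wA=R\Gamma(X,\wR)$, and let $\Gamma$ be the $\wA$-bimodule attached by 1.4 to the classes $\sigma_i$. The algebra $\wA$ acts on $\cR'(\rho)$ through (2.2). Set
$$
\cG(\rho)=\Gamma\otimes_{\wA}\wR(\rho),\qquad\cG'(\rho)=\Gamma\otimes_{\wA}\cR'(\rho).
$$
The object underlying $\cG(\rho)$ is $\Gamma_+\cR(\rho)$. Since $h$ is proper, $h_*$ commutes with colimits, so
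\begin{equation}
\gr\cG(\rho)\simeq h_*\cG'(\rho),
\end{equation}
compatibly with products on the right. We first prove the analogue of the theorem on $Y$, where objects are graded by $(n,b)$. Let $j'$ be the inclusion of $Y\setminus E$ in $Y$.

\begin{prop}
The part of $\cG'$ of degree $n=0$ is $j'_!\Lambda$, placed in degree $b=0$. For every character $\alpha$, the resulting morphism
$$
\Phi':\cG'(\alpha)_{-n,-b}\longrightarrow\cHom(\cR'(\alpha^{-1})_{n,b},\Lambda_Y)
$$
is an isomorphism.
\end{prop}

\begin{proof}
On $Y\setminus E$ the $\sigma_i$ act by zero on the cohomology of the stalks. There $\cG'(\alpha)=\cR'(\alpha)$ is a local system of rank one in degree $(0,0)$, and both assertions are clear.

Let $y\in E_I^\circ$ with $I\neq\emptyset$, and let $V$ be an adapted polydisc. By Verdier duality, the sections on $V$ of the target of $\Phi'$ are dual to $B_c(\alpha^{-1})$, up to a shift by $2m$. By Proposition 2.3.1 (3) and (1.1), either both stalks at $y$ vanish, or multiplication by an invertible element reduces us to the case $\alpha=1$. We assume the latter.

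The class $\sigma_i$ acts on $B$ and $B_c$ as $\tau_i$ for $i\in I$, and as zero otherwise. Both modules are free over $\Lambda[\tau_i,\,i\in I]$. Their local cohomology is thus concentrated in degree $|I|$, and (1.1) degenerates. Taking stalks and taking sections with compact support commute with colimits. Therefore
\begin{align*}
H^*(\cG'_y)&=\bigoplus_{\mu\geq\mathbf 1}\textstyle\bigwedge(\theta_i)\,\tau^{-\mu}\,[-|I|],\\
H^*_c(V,\cG')&=\bigoplus_{\mu\geq\mathbf 1}\textstyle\bigwedge(\theta_i)\,\tau^{-\mu}w\,[-|I|],
\end{align*}
where $\mu\in\NN^I$ and $\mathbf 1=(1,\ldots,1)$. The first space lives in degrees $n<0$. This proves the first assertion.

The part of degree $n=0$ of the second space is $\bigwedge(\theta_i)\,\tau^{-\mathbf 1}w\,[-|I|]$. By Proposition 2.3.1 (2), its part of cohomological degree $2m$ is spanned by $\theta_I\tau^{-\mathbf 1}w$, where $\theta_I$ is the product of all the $\theta_i$. By the first assertion this line is $H^{2m}_c(V\setminus E)$, on which integration does not vanish.

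The classes in $H^*(\cG'_y)$ come from $\Gamma\otimes_{\wA}R\Gamma(V,\cR')$. Right multiplication by an element of $B_c$ is a morphism of left modules from $R\Gamma(V,\cR')$ to a shift of $R\Gamma_c(V,\cR')$. By naturality of (1.1), the product
$$
H^*(\cG'_y)\otimes B_c\longrightarrow H^*_c(V,\cG')
$$
is therefore given, up to sign, by
$$
(\theta\,\tau^{-\mu})\cdot(\theta'\,\tau^{\mu'-\mathbf 1}w)=\theta\theta'\,\tau^{\mu'-\mu-\mathbf 1}w\qquad(\mu,\mu'\geq\mathbf 1).
$$
The right-hand side is zero unless $\mu'\leq\mu$. If moreover it has degree $n=0$, then $\mu'=\mu$, because all the $N_i$ are positive. So the pairing is the orthogonal sum, over $\mu$, of copies of the pairing on $\bigwedge(\theta_i)$ given by the coefficient of $\theta_I$. It is perfect. This holds for all small $V$, so $\Phi'$ is an isomorphism at $y$.
\end{proof}

Localization makes the filtration infinite in each degree $n$. To come back from $Y$ to $X$ we need the following lemma.

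\begin{lem}
For all $x\in X$ and $n\in\ZZ$, the filtered complex $\cG(\rho)_{n,x}$ is bounded.
\end{lem}

\begin{proof}
By Proposition 2.4.1, $M=H^*(\wR(\rho)_x)$ is a finite module over $\Lambda[\hbar][\sigma_i]$. For the grading by $n$, the $\sigma_i$ have positive degree and $\hbar$ has degree zero. By Serre's finiteness theorem, each $H^p_{(\sigma_i)}(M)_n$ is a finite $\Lambda[\hbar]$-module. It is graded by $b$, which $\hbar$ lowers, so it vanishes for $b\gg0$. We conclude by (1.1).
\end{proof}

We can now finish the proof. Let $x\in D$. By (3.1) and Proposition 3.2.1, $\gr\cG_{0,x}=0$. By Lemma 3.2.2, all the $F^b\cG_{0,x}$ vanish. Outside $D$ the morphism $\cG\to\wR$ is an isomorphism. Hence $F^b\cG_0$ is $j_!\Lambda$ for $b\leq0$ and is zero for $b>0$. This proves (1), and gives a filtered morphism $\cG_0\to\Lambda_X$.

Multiplication now defines a filtered morphism
$$
\Phi:\cG(\rho)_{-n}\longrightarrow\cHom(\wR_n(\rho^\vee),\Lambda_X),
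$$
whose underlying morphism is that of (2). Both sides are exact in $\rho$ and $\Phi$ is natural, so we may assume that $\rho$ is a character $\alpha$. The filtration of the target is finite. Since $h^!\Lambda_X=\Lambda_Y$, its graded piece of degree $-b$ is
$$
\cHom(h_*\cR'(\alpha^{-1})_{n,b},\Lambda_X)\simeq h_*\cHom(\cR'(\alpha^{-1})_{n,b},\Lambda_Y).
$$
The composite $j_!\Lambda=h_*j'_!\Lambda\to h_*\Lambda_Y\to\Lambda_X$ is the natural inclusion, since a morphism from $j_!\Lambda$ is determined by its restriction to $X\setminus D$. It follows that $\gr\Phi=h_*\Phi'$, which is an isomorphism. By Lemma 3.2.2 and 1.1, $\Phi$ is an isomorphism on every stalk. The last equality in (2) is biduality for constructible complexes.\qed

\subsection{Homogeneous polynomials}
We now assume that $f$ is homogeneous of degree $r$. The following statement is the counterpart for complexes of \cite[Theorem 3.1.1]{D-L1}.

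\begin{theorem}
For every $\rho$ and every $n\in\ZZ$ there is an isomorphism
$$
(\Gamma_+\bA(\rho))_{-n-r}\simeq\RHom_\Lambda(\bA(\rho^\vee)_n,\Lambda).
$$
\end{theorem}

\begin{proof}
The complexes $\cR_n(\rho)$ are equivariant under positive real homotheties, so $\bA(\rho)$ maps isomorphically to the stalk of $\cR(\rho)$ at the origin. By Theorem 3.1.1 the left-hand side is the stalk of $\cI_{n+r}(\rho)$ at the origin. It vanishes for $n<0$. For $n\geq0$, division of jets by $t$ gives an isomorphism $X_{n+r,0}\simeq X_n\times\CC^{m(r-1)}$ compatible with $\bar f$. So this stalk is $R\Gamma_c(X,\cI_n(\rho))[2m]$, which is the right-hand side by Verdier duality.
\end{proof}

In the Cohen--Macaulay case one gets a functional equation for the individual Betti numbers. Put
$$
P(T,u)=\sum_{n,i}\dim H_c^{2(n+1)m-i}(X_n,\Lambda)\,T^nu^i.
$$
This is the Hilbert series of $A$.

\begin{cor}
If $A$ is a Cohen--Macaulay $\Lambda[\sigma_i]$-module of dimension $d$, then
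$$
P(T^{-1},u^{-1})=(-u)^d\,T^r\,P(T,u).
$$
\end{cor}

\begin{proof}
By (1.1), the cohomology of $\Gamma_+\bA$ is $H^d_{(\sigma_i)}(A)[-d]$. The Hilbert series of $H^d_{(\sigma_i)}(A)$ is the expansion of $(-1)^dP$ at $T=\infty$, as one sees from a finite free resolution. Now apply Theorem 3.3.1.
\end{proof}

\section{Degree zero and nearby cycles}

\subsection{}
In this section $\Lambda=\CC$ and $x$ is a point of $D$. Put $M(\rho)=H^*(\cR(\rho)_x)$. Theorem 3.1.1 and (1.1) give spectral sequences
\begin{equation}
E_2^{p,q}=H^p_{(\sigma_i)}(M(\rho))^q_{-n}\Longrightarrow H_c^{p+q+2nm}(X_{n,x},\bar f^*\cL_\rho),
\end{equation}
whose abutment is zero for $n\leq0$.

In particular, in degree zero $\cR(\rho)_x$ is isomorphic to the cone of $\Gamma_+\cR(\rho)_x\to\cR(\rho)_x$. Let $\check H^p$ denote the cohomology of the \v Cech complex of the localizations at the $\sigma_i$, and let $B_x$ be a small ball centered at $x$. We obtain a spectral sequence, natural in $\rho$,
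\begin{equation}
E_2^{p,q}=\check H^p(M(\rho))^q_0\Longrightarrow H^{p+q}(B_x\setminus D,f^*\cL_\rho).
\end{equation}
Its left-hand side involves only the $\cR_n(\rho)$ with $n$ large. It corresponds to the limit $s\to-\infty$ in \cite[\S4]{D-L1}.

\subsection{Relation with the monodromy}
Let $F_x$ be the Milnor fiber of $f$ at $x$. For a root of unity $\alpha$, set
$$
\beta_\alpha(n)=\sum_{l\leq n}\dim H^*_c(X_{l,x},\bar f^*\cL_\alpha).
$$

\begin{theorem}
Exactly one of the following holds.
\begin{enumerate}
\item[(1)] The function $\beta_\alpha$ is identically zero, and $\alpha$ is not an eigenvalue of the monodromy on any $H^i(F_x,\CC)$.
\item[(2)] There are an integer $d\geq1$ and a constant $C>0$ such that $\beta_\alpha(n)\sim Cn^d$. The Jordan blocks of the monodromy on $H^*(F_x,\CC)$ for the eigenvalue $\alpha$ have size at most $d$.
\end{enumerate}
\end{theorem}

\begin{proof}
The monodromy is real, so it has the same Jordan blocks for $\alpha$ and $\alpha^{-1}$.

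Suppose first that $M(\alpha)$ is finite dimensional. It is then equal to its own local cohomology and lives in degrees $\geq0$, so it vanishes by (4.1). Hence $\beta_\alpha=0$, again by (4.1). The part of degree zero of $M(\alpha)$ is $H^*(B_x\setminus D,f^*\cL_\alpha)$, and the Wang sequence of the Milnor fibration gives (1).

Otherwise $M(\alpha)$ has Krull dimension $d\geq1$. By local duality over $\CC[\sigma_i]$, the graded dual of $H^p_{(\sigma_i)}(M(\alpha))$ is a finite module of dimension at most $p$. It has dimension $d$ for $p=d$, and is zero for $p>d$. So, summed over the degrees $-l$ with $1\leq l\leq n$, the column $p=d$ of (4.1) has dimension $\sim Cn^d$ with $C>0$, and the other columns have dimension $O(n^{d-1})$. Thus $\beta_\alpha(n)\sim Cn^d$.

Assume that there is a Jordan block of size $k$ on $H^i(F_x,\CC)$. Let $\rho=\CC[\gamma]/(\gamma-\alpha)^k$, the generator of $\ZZ$ acting by $\gamma$, and let $N$ be the endomorphism $\gamma-\alpha$ of $\rho$. By the Wang sequence, $H^i(B_x\setminus D,f^*\cL_\rho)$ maps onto the invariants of $H^i(F_x,\CC)\otimes\rho$, on which $N^{k-1}\neq0$.

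The rotations $t\mapsto e^{\sqrt{-1}\,\vartheta}t$ act on $X_n$ over $X$ and multiply $\bar f$ by $e^{\sqrt{-1}\,n\vartheta}$. Letting $\vartheta$ run from $0$ to $2\pi$ shows that $\gamma^n$ acts trivially on $M(\rho)_n$. Since $N$ is nilpotent, it acts by zero on $M(\rho)_n$ for $n>0$, and hence on the left-hand side of (4.2). By exactness in $\rho$, the module $M(\rho)$ has dimension at most $d$. So only the columns $0\leq p\leq d-1$ of (4.2) can be non zero, and $N^d=0$ on the abutment. Therefore $k\leq d$.
\end{proof}

\section*{Appendix}

We keep the notation of 2.2 and 2.3.

\begin{lemAone}
Let $K\in\cK$, let $n$ be finite, and let $\varphi_0$ belong to $\Sigma=\{n_K=n,\ b_K=b\}$. Let $K'\in\cK$ be a neighborhood of $K$ such that $f\circ\varphi_0$ has no zero in $K'\setminus K$. For $\varphi\in\Sigma$ close to $\varphi_0$, the function $f\circ\varphi$ has no zero in $K'\setminus K$, and $\tilde\varphi|_{K'}$ and the divisors $\tilde\varphi^*E_i|_{K'}$ depend continuously on $\varphi$.
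\end{lemAone}

\begin{proof}
The first assertion follows from the semicontinuity of $n_{K'}$. Let $Q_\varphi$ be the monic polynomial of degree $b$ defining the common zeros of the $g_l\circ\varphi$ in $K$. Suppose that a sequence $\varphi_a$ converges to $\varphi$ in $\Sigma$. Any limit point of the $Q_{\varphi_a}$ is monic of degree $b$, has its roots in $K$, and divides all the $g_l\circ\varphi$. So it equals $Q_\varphi$. Thus $Q_\varphi$ is continuous in $\varphi$.

By the maximum principle on $K'$, the functions $(g_l\circ\varphi)/Q_\varphi$ are continuous in $\varphi$ too. They have no common zero on $K'$, and they define $\tilde\varphi$ as a map to $Y\subset X\times\PP^k$. The assertion on divisors then follows from Rouch\'e's theorem.
\end{proof}

Let $V$ be an adapted polydisc, let $\mu\in\NN^I$, and put $\nu(\mu)=\sum\nu_i\mu_i$. Let $\mathcal P$ be the affine space of families $P=(P_i)_{i\in I}$ of monic polynomials of degrees $\mu_i$. Let $\mathcal P_K$ be the subset where all the roots lie in $K$. We put $P_l=1$ for the other coordinates $y_l$ of $V$.

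\begin{lemAtwo}
Let $\varphi_0\in S'(K,V;\mu)$ and $P^0=P_{\varphi_0}$. Near $(\varphi_0,P^0)$ there is a holomorphic map $G:H\times\mathcal P\to\CC^{\nu(\mu)}$, whose partial differential in $\varphi$ is surjective, such that for $P\in\mathcal P_K$ one has $G(\varphi,P)=0$ if and only if $\varphi\in Z_P$. The tangent space to $Z_{P^0}$ at $\varphi_0$ consists of the $\xi\in H$ whose germ at each root of $\prod P^0_i$ lies in the image of the matrix
$$
\Theta=dh(\tilde\varphi_0)\cdot{\rm diag}(P^0_l).
$$
\end{lemAtwo}

\begin{proof}
Take $K'$ as in Lemma A.1, with $\tilde\varphi_0(K')\subset V$. Let $\cA$ be the Banach algebra of continuous functions on $K'$ holomorphic in the interior. Write $y_l\circ\tilde\varphi_0=P_l^0u_l^0$, so that $u^0_i$ is a unit of $\cA$ for $i\in I$. For $(P,u)$ near $(P^0,u^0)$ in $\mathcal P\times\cA^m$, put
$$
\Xi(P,u)=h\bigl((P_lu_l)_l\bigr)\in\cA^m.
$$
The partial differential of $\Xi$ in $u$ at $(P^0,u^0)$ is $\Theta$. Its determinant is a unit times the polynomial $\delta=\prod(P_i^0)^{\nu_i}$, whose roots are interior to $K'$. So $\Theta$ is injective, and its image contains $\delta\cA^m$. This image is closed and is defined by conditions on the germs at the roots of $\delta$. By the Smith normal form at each root, it has codimension $\deg\delta=\nu(\mu)$.

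Choose a complement $W$ of the image consisting of polynomial maps. By the inverse function theorem,
$$
(P,u,\xi)\longmapsto(P,\Xi(P,u)+\xi),\qquad\xi\in W,
$$
is biholomorphic near $(P^0,u^0,0)$. Let $G(\varphi,P)$ be the $W$-component of its inverse at $(P,\varphi|_{K'})$. The partial differential of $G$ in $\varphi$ is surjective because $W\subset H$, and its kernel is as stated.

If $G(\varphi,P)=0$ and $P\in\mathcal P_K$, then $\tilde\varphi=(P_lu_l)_l$ on $K'$, with $u_i$ a unit for $i\in I$. So $\varphi\in Z_P$. Conversely, if $\varphi\in Z_P$ is close to $\varphi_0$, then $\tilde\varphi=(P_lu_l)_l$ with $u$ close to $u^0$, by Lemma A.1. So $G(\varphi,P)=0$.
\end{proof}

\begin{lemAthree}
The map $S'(\{0\},V;\mu)\to(\CC^\times)^I$ given by the leading coefficients of the $y_i\circ\tilde\varphi$ is a weak homotopy equivalence.
\end{lemAthree}

\begin{proof}
We may assume that $V$ has radius one. Let $\Psi$ be the space of continuous maps $\psi:\bar\Delta\to V$, holomorphic on $\Delta$, such that $y_i\circ\psi=t^{\mu_i}e^{v_i}$ for $i\in I$, with $v_i$ continuous on $\bar\Delta$ and holomorphic on $\Delta$. The condition on $v_i$ is ${\rm Re}\,v_i<0$, which is convex, and $v_i$ is determined modulo $2\pi\sqrt{-1}\,\ZZ$. The other coordinates range over convex sets. So the leading coefficients give a homotopy equivalence $\Psi\to(\CC^\times)^I$.

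It remains to consider the continuous injection $\Psi\to S'(\{0\},V;\mu)$ given by $\psi\mapsto h\circ\psi$. It commutes with the rescalings $t\mapsto\lambda t$, $0<\lambda\leq1$, which are homotopic to the identity on both spaces. By Lemma A.1, every continuous map from a compact space to $S'(\{0\},V;\mu)$ factors continuously through $\Psi$ after rescaling by a small $\lambda$. Applying this to spheres and to balls shows that the injection is a weak homotopy equivalence.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B-C} D.~Benson, J.~Carlson, \emph{Projective resolutions and Poincar\'e duality complexes}, Trans. Amer. Math. Soc. \textbf{342} (1994), 447--488.

\bibitem{Bi} F.~Bittner, \emph{On motivic zeta functions and the motivic nearby fiber}, Math. Z. \textbf{249} (2005), 63--83.

\bibitem{Bu} N.~Budur, \emph{Loops and mirrors}, arXiv:2611.14110.

\bibitem{BBLN} N.~Budur, J.~Fern\'andez de Bobadilla, Q.~T.~L\^e, H.~D.~Nguyen, \emph{Cohomology of contact loci}, J. Differential Geom. \textbf{120} (2022), 389--409.

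\bibitem{B-S-Z} N.~Budur, Q.~Shi, H.~Zuo, \emph{The monodromy conjecture for remarkable poles}, arXiv:2611.30999.

\bibitem{D-Y} D.~Davis, R.~Yang, \emph{Multivariate V-filtrations and the Strong Monodromy Conjecture for hyperplane arrangements}, arXiv:2605.25314.

\bibitem{D-L1} J.~Denef, F.~Loeser, \emph{Motivic Igusa zeta functions}, J. Algebraic Geom. \textbf{7} (1998), 505--537.

\bibitem{D-L2} J.~Denef, F.~Loeser, \emph{Germs of arcs on singular algebraic varieties and motivic integration}, Invent. Math. \textbf{135} (1999), 201--232.

\bibitem{D-M} J.~Denef, D.~Meuser, \emph{A functional equation of Igusa's local zeta function}, Amer. J. Math. \textbf{113} (1991), 1135--1152.

\bibitem{E-L-M} L.~Ein, R.~Lazarsfeld, M.~Musta\c t\u a, \emph{Contact loci in arc spaces}, Compos. Math. \textbf{140} (2004), 1229--1244.

\bibitem{Es} A.~Esterov, \emph{The monodromy conjecture for high order poles, and norms of residue antiderivatives}, arXiv:2610.22111.

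\bibitem{G-P} S.~Ganatra, D.~Pomerleano, \emph{Symplectic cohomology rings of affine varieties in the topological limit}, Geom. Funct. Anal. \textbf{30} (2020), 334--456.

\bibitem{Gr} J.~Greenlees, \emph{Commutative algebra in group cohomology}, J. Pure Appl. Algebra \textbf{98} (1995), 151--162.

\bibitem{K-V} M.~Kapranov, E.~Vasserot, \emph{Vertex algebras and the formal loop space}, Publ. Math. IH\'ES \textbf{100} (2004), 209--269.

\bibitem{Lu} J.~Lurie, \emph{Higher Algebra}, version of September 2017.

\bibitem{Mc} M.~McLean, \emph{Floer cohomology, multiplicity and the log canonical threshold}, Geom. Topol. \textbf{23} (2019), 957--1056.

\bibitem{St} R.~Stanley, \emph{Linear Diophantine equations and local cohomology}, Invent. Math. \textbf{68} (1982), 175--193.

\end{thebibliography}

\end{document}
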